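\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{mtheorem}{Theorem}
\renewcommand{\themtheorem}{\Alph{mtheorem}}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Question}[equation]{Question}
\theoremstyle{definition}
\newtheorem{Definition}[equation]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cU}{\mathcal U}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fY}{\mathfrak Y}
\newcommand{\hvol}{\widehat{\operatorname{vol}}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Spec}{Spec}
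\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{The Sign of Scalar Curvature on Birational Models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a complex projective manifold of any dimension is uniruled if and only if some smooth blowup of it carries a K\"ahler metric of positive scalar curvature. This extends G. Brown's classification of positive scalar curvature K\"ahler surfaces to projective manifolds of all dimensions. By examples of Z. Sha and J. Wang, the blowup cannot be omitted. For the remaining projective manifolds we find the best lower bound for scalar curvature on blowups. The main new ingredient is that every projective klt variety can be resolved by a sequence of blowups of Fano type.
\end{abstract}

\maketitle
\tableofcontents

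\section{Introduction}

\subsection{Overview}
By a \emph{blowup} of a projective manifold $M$ we mean a birational morphism $M'\to M$ from a projective manifold. Its center is a closed subscheme, which need not be smooth. We write $\Vol(\omega)=[\omega/2\pi]^n$ for the volume of a K\"ahler metric and $\vol(K_M)$ for the volume of the canonical bundle.

\begin{mtheorem}[Main Theorem]\label{A}
Let $M$ be a projective manifold of dimension $n\ge2$.
\begin{enumerate}
\item If $M$ is uniruled, then some blowup of $M$ has a K\"ahler metric of positive scalar curvature.
\item In all cases, the infimum of $\Vol(\omega)$ over all K\"ahler metrics with $S(\omega)\ge -n$ on all blowups of $M$ equals $\vol(K_M)$.
\end{enumerate}
\end{mtheorem}

G. Brown \cite{Bro} showed that the scalar curvature of a K\"ahler metric can be uniformly approximated on the blowup of a point. That positivity survives such a blowup when $n\geq3$ is due to N. Hitchin \cite{Hit}. Using the metrics of S.-T. Yau \cite{Yau} on ruled surfaces, Brown deduced that every uniruled K\"ahler surface has a K\"ahler metric of positive scalar curvature. He conjectured the same in all dimensions \cite[Conjecture 7.4]{Bro}, strengthening a conjecture of X. Yang \cite{Yang}.

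Blowups along submanifolds have since been treated by Z. Miao and B. Yang \cite{MY}; see also \cite{SW1}. The conjecture, however, is false. For each $n\ge3$, Z. Sha and J. Wang \cite{SW2} found a uniruled projective manifold on which every K\"ahler metric has negative total scalar curvature. Theorem~\ref{A} shows that the classification does hold once birational models are allowed. To our knowledge this form of the question goes back to Yau.

\begin{mtheorem}\label{B}
For a projective manifold $M$ of dimension $n\geq 2$ the following are equivalent.
\begin{enumerate}
\item Some blowup of $M$ has a K\"ahler metric of positive total scalar curvature.
\item Some blowup of $M$ has a K\"ahler metric of positive scalar curvature.
\item Every projective manifold birational to $M$ has a blowup with a K\"ahler metric of positive scalar curvature.
\item $K_M$ is not pseudoeffective.
\item $M$ is uniruled.
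\end{enumerate}
\end{mtheorem}

The new content is that (5) implies (2) and (3). The blowup theorems above pass positivity on from a manifold that already has it. When $n\ge3$ the natural source of positivity is a Mori fiber space, which is singular, so we need a blowup theorem that starts from a singular variety. S. Boucksom, M. Jonsson and A. Trusiani \cite{BJT} showed that coercivity of the Mabuchi functional passes to a resolution of Fano type, provided that one exists. We show that a \emph{tower} of such morphisms always exists.

Call a birational morphism $\pi:Y'\to Y$ of normal projective varieties a \emph{Fano blowup} if
\begin{itemize}
\item there is an effective $\pi$-exceptional $\Q$-Cartier divisor $\Xi$ with $-\Xi$ $\pi$-ample, and
\item there is a klt pair $(Y',\Delta)$ with $-(K_{Y'}+\Delta)$ $\pi$-ample.
\end{itemize}
The blowup of a manifold along a submanifold of codimension at least two is an example.

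\begin{mtheorem}\label{C}
Every projective klt variety has a resolution of singularities which is a finite composition of Fano blowups.
\end{mtheorem}

For terminal threefolds, a resolution of this kind is due to J. A. Chen \cite{JC}. Our proof follows the pattern of the weighted resolution algorithms of Abramovich--Temkin--W\l odarczyk \cite{ATW} and McQuillan \cite{McQ}, with the multiplicity replaced by C. Li's normalized volume \cite{Li1}.

We then attach to a polarized variety a number $\tau(L)$, defined by intersection theory. It is positive on Mori fiber spaces and lower semicontinuous under Fano blowups. On a manifold it is a lower bound for the scalar curvature that can be achieved in $2\pi c_1(L)$. This last step uses the equation and the variational criterion of Sha \cite{Sha1,Sha2}.

Part (2) of Theorem~\ref{A} is related to work of Chen--Xiong--Zhang \cite{CXZ}. They proved the lower bound, and obtained equality when $K_M$ is nef and on point blowups of such manifolds.

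\subsection{Organization}
Section 2 sets up a stratification of klt singularities. Section 3 uses it to prove Theorem~\ref{C}. Section 4 defines and estimates $\tau$, and section 5 turns a bound on $\tau$ into a metric. Theorem~\ref{A} is proved in section 6. Section 7 contains the proof of Theorem~\ref{B} and says what remains open.

\subsection{Conventions}
We work over $\C$, and points are closed points. A klt variety is normal and $\Q$-Gorenstein. Boundaries are effective $\Q$-divisors, and $A_{Y,\Delta}$ is the log discrepancy. Pullbacks of divisor classes are often left implicit. We set $S(\omega)=\tr_\omega\Ric(\omega)$, which is half the Riemannian scalar curvature. Its average in the class $2\pi c_1(L)$ is
\[\overline S(L)=-n\,K\cdot L^{n-1}/L^n,\]
and we use this formula as a definition on normal varieties.

\section{Strata of klt Singularities}

\subsection{Weightings and cones}
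Fix $n\ge2$. A \emph{germ} is a point of an $n$-dimensional klt variety, considered up to isomorphism of its complete local ring $(R,\fm)$. A \emph{family of germs} is a flat morphism with a section over a smooth base $B$, with normal $\Q$-Gorenstein total space and $n$-dimensional klt fibers.

A class of germs is \emph{open} if it cuts out a Zariski open subset of $B$ in every family. Closedness can be tested after a proper surjective base change, so we may also use singular bases by resolving them. In particular, the points of a klt variety that lie in an open class form an open set.

Let $x=(x_l)$ generate $\fm$, and give $x_l$ a real weight $a_l>0$. Let $F^\mu$ be the ideal generated by the monomials $x^\alpha$ with $a\cdot\alpha\geq\mu$. We call such a filtration a \emph{weighting}. The ring $\gr_FR$ is an $n$-dimensional quotient of $\C[x]$. We use two elementary facts.
\begin{enumerate}[label=(W\arabic*)]
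\item Suppose $\gr_FR=\C[x]/(g_j)$ is any homogeneous presentation. Then any lifts of the $x_l$ define $F$, and each $g_j$ is the initial form of a relation among them. If $\iota:\gr_FR\to\C[x]$ is a graded linear section, every element of $R$ has a unique expansion $\sum_\lambda\iota(c_\lambda)$ with $\deg c_\lambda=\lambda$. It lies in $F^\mu$ exactly when $c_\lambda=0$ for $\lambda<\mu$.
\item Suppose the $x_l$ satisfy relations with initial forms $g_j$, and $\C[x]/(g_j)$ is an $n$-dimensional domain. Then this ring equals $\gr_FR$, since it surjects onto it.
\end{enumerate}

A \emph{cone} is a finitely generated algebra $G$, graded by nonnegative reals, with $G_0=\C$ and $\Spec G$ klt. It is \emph{presented in degrees $\Gamma$} if it has generators and relations whose degrees lie in $\Gamma$. A \emph{family of cones} is a flat finitely generated graded algebra over a smooth base, with normal $\Q$-Gorenstein total space, whose fibers are cones. In a flat finitely generated graded family, a presentation of one fiber spreads out to a neighborhood by Nakayama's lemma.

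Let $\Gamma\subset(0,\infty)$ be finite. A \emph{rounding} is a $\Q$-linear function $\ell$ on the span of $\Gamma$, with $\ell(\Gamma)\subset\mathbb Z_{>0}$, such that $\ell(\lambda)>\ell(\gamma)$ whenever $\gamma\in\Gamma$ and $\lambda>\gamma$ is a sum of elements of $\Gamma$. One gets a rounding by scaling a close rational approximation of the identity. It preserves initial forms whose degrees lie in $\Gamma$. It also gives a cone a $\C^*$-action that contracts it to its vertex.

\begin{Lemma}\label{deg}
Let $U$ be an affine klt variety with $K_U$ torsion. Let $\cJ^\bullet$ be the filtration defined by finitely many regular functions with positive integer weights, and suppose that $N=\Spec\gr_\cJ\cO_U$ is a normal variety. Then $N$ and
\[\mathcal D=\Spec\bigoplus_{k\in\mathbb Z}\cJ^ku^{-k}\]
are normal and $\Q$-Gorenstein. If $N$ is klt and $y\in V(\cJ^1)$, then every open class containing the germ $(N,y)$ contains $(U,y)$.
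\end{Lemma}
\begin{proof}
The divisor $N=\{u=0\}$ is principal, prime and normal, and its complement is $U\times\C^*$. So $\mathcal D$ is normal and $K_{\mathcal D}$ is torsion. By adjunction $K_N$ is torsion. For the last claim use the family $u:\mathcal D\to\mathbb A^1$ with the section through $y$.
\end{proof}

In particular, if $\gr_FR$ is a normal domain then it is $\Q$-Gorenstein. To see this, choose algebraic generators by (W1), round the weights, and use (W2).

\subsection{The normalized volume}
The \emph{local volume} $\hvol(R)$ of a germ is the infimum of $A(v)^n\vol(v)$ over valuations centered at the point \cite{Li1}. A cone is \emph{K-semistable} if the valuation given by its grading attains this infimum at the vertex. We need the following theorems.
\begin{enumerate}[label=(V\arabic*)]
\item We have $0<\hvol\le n^n$, with equality on the right exactly at smooth points \cite{LiuX}. For fixed $n$, the set of local volumes has no positive accumulation point \cite{XZ3}.
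\item In a family of germs, $\hvol$ is constructible and lower semicontinuous \cite{BL,Xu}.
\item A minimizing valuation exists and is unique up to scaling. Its graded ring is a K-semistable cone with the same local volume. Conversely, a quasi-monomial valuation whose graded ring is a K-semistable cone is a minimizer \cite{Blu,Xu,LX,XZ1,XZ2}.
\item In a family of germs with constant $\hvol$, scale the minimizers to have $A=1$. Then their valuation ideals are the restrictions of ideals on the total space whose quotients are finite and flat over the base. The associated graded algebra is a family of cones \cite[Theorem 1.1]{ZC}.
\end{enumerate}
A weighting whose graded ring is a domain comes from a valuation. This valuation is quasi-monomial because the graded ring has dimension $n$. So (V3) applies to weightings.

\subsection{Strata}
For a class $\cK$ of $n$-dimensional cones, let $\cS(\cK)$ be the class of germs having a weighting $F$ with $\gr_FR\in\cK$.

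\begin{Definition}
A \emph{stratum} is a pair $(\cU,\cK)$, where $\cU$ is an open class of germs and $\cS=\cS(\cK)$ satisfies the following.
\begin{enumerate}[label=(S\arabic*)]
\item $\cS\subset\cU$, the germs in $\cS$ are singular, and $\cU\setminus\cS$ is open.
\item Each germ in $\cS$ has only one weighting $F$ with $\gr_FR\in\cK$.
\item In a family of germs in $\cS$, the ideals $F^\mu$ are the restrictions of ideals on the total space whose quotients are finite and flat over the base.
\item $\cK$ is open in families of cones.
\item There is a finite set $\Gamma\subset(0,\infty)$, with least element $b$, such that every $G\in\cK$ is presented in degrees $\Gamma$ and has $G_b\ne0$.
\end{enumerate}
\end{Definition}

The base in (S3) is reduced, so the ideals there form a multiplicative filtration. Its graded algebra is flat, and by (S5) it is finitely generated.

\begin{Lemma}\label{first}
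Let $U$ be a finite disjoint union of $n$-dimensional klt varieties whose least local volume is $\nu<n^n$. There is a stratum such that all germs of $U$ lie in $\cU$ and $\cU\setminus\cS=\{\hvol>\nu\}$.
\end{Lemma}
\begin{proof}
Let $\cK_*$ be the class of K-semistable cones with local volume $\nu$ and least positive degree $1$. By (V3), $\cS(\cK_*)=\{\hvol=\nu\}$, and the weighting is that of the minimizer with $v(\fm)=1$. This gives (S2). In (V4) the number $v(\fm)$ is determined by the colengths of the valuation ideals, so it is locally constant. This gives (S3).

In a family of cones, both the Hilbert function and the degree of a local pluricanonical generator are locally constant. Hence so is the normalized volume of the grading. By (V2), $\cK_*$ is therefore open.

Given a finite set $\Gamma\subset[1,\infty)$ containing $1$, let $\cK\subset\cK_*$ consist of the cones presented in degrees $\Gamma$. Put $\cU=\{\hvol>\nu\}\cup\cS(\cK)$. Presentations spread out, so (S4) holds, and $\cU$ is open by (V2) and (V4). Now (S1) follows from (V1) and (V2). As $\Gamma$ grows, the corresponding open subsets of $U$ increase and cover $U$. So one of them is all of $U$.
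\end{proof}

The axioms force a strong structure on the cones. For $G\in\cK$, let $m(G)$ be the dimension of the space of derivations of $G$ of degree $-b$.

\begin{Lemma}\label{split}
Let $(\cU,\cK)$ be a stratum, $G\in\cK$ and $m=m(G)$.
\begin{enumerate}
\item $G=C[w_1,\dots,w_m]$, where $\deg w_k=b$ and $C$ is a cone with no nonzero derivation of negative degree. Every derivation of $G$ of negative degree is a constant combination of the $\partial/\partial w_k$.
\item Every point of $\Spec G$ lies in $\cU$. Those in $\cS$ lie over the vertex of $\Spec C$.
\item In a flat finitely generated graded family over a smooth base with fibers in $\cK$, the function $m$ is upper semicontinuous. If it is constant, the splitting in (1) holds for the family, locally on the base.
\end{enumerate}
\end{Lemma}
\begin{proof}
(1) Let $\delta\ne0$ be a derivation of degree $-e<0$. It is locally nilpotent. If $\delta(G)\subset G_{>0}$, then $\exp\delta$ fixes the vertex but does not preserve the weighting given by the grading. This contradicts (S2). So $\delta w=1$ for some $w\in G_e$, and hence $e\geq b$. If $e>b$, multiplying $\delta$ by a nonzero element of $G_b$ gives a derivation of the kind just excluded. So $e=b$.

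It follows that the derivations of negative degree commute and embed in $G_b^*$. Choose $w_k\in G_b$ dual to a basis of them. Then $G=C[w]$, where $C$ is their common kernel. A derivation of $C$ of negative degree extends to one of $G$ that kills every $w_k$, so it vanishes.

(2) The first claim follows from the $\C^*$-action, since the vertex lies in $\cU$. Let $z\in\Spec G$ lie in $\cS$, and write $F_z^\mu\subset G$ for its weighting. Apply (S3) to $\Spec G\times\mathbb A^1$ with the section $u\mapsto u\cdot z$. The maps
\[G_{<\mu}\longrightarrow G/F_{u\cdot z}^\mu\]
form a morphism of vector bundles on $\mathbb A^1$. It is an isomorphism at $u=0$, hence for general $u$. By (S2) it is equivariant, so it is an isomorphism at $u=1$. Thus $G=G_{<\mu}\oplus F_z^\mu$ for every $\mu$.

For $f\in G_\mu$, let $\varphi(f)$ be its component in $F_z^\mu$. Then $\varphi$ is a ring automorphism, and $\varphi-\mathrm{id}$ lowers degrees. So $\log\varphi$ is a sum of derivations of negative degree, and $\varphi$ fixes $C$. Therefore $C_{>0}=\varphi(C_{>0})$ vanishes at $z$.

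(3) Choose a local presentation of the family. The derivations of degree $-b$ are the kernel of a map of vector bundles, compatibly with restriction to fibers. This gives semicontinuity. If $m$ is constant, the kernel is a subbundle. Its sections commute because they do so on each fiber, and we choose dual elements $w_k$ as before.
\end{proof}

We will also use the following remark. Suppose $C$ has no derivation of negative degree, and give the $w_k$ \emph{any} degree $e>0$. Then
\begin{equation}\label{kernel}
C\text{ is the common kernel of the derivations of }C[w]\text{ of negative degree.}
\end{equation}
Indeed, such a derivation restricts on $C$ to $\sum w^\beta\delta_\beta$, where each $\delta_\beta$ is a derivation of $C$ of negative degree.

\section{Resolution by Fano Blowups}

A \emph{model} is a separated irreducible Deligne--Mumford stack $\fY$ of finite type and dimension $n$, with klt \'etale charts, abelian and generically trivial stabilizers, and projective coarse space. Its germs are those of its charts. A birational morphism of models is \emph{admissible} if it induces a Fano blowup of coarse spaces.

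\begin{Proposition}\label{remove}
Let $(\cU,\cK)$ be a stratum and $\fY$ a model whose germs lie in $\cU$. Finitely many admissible morphisms lead to a model whose germs lie in $\cU\setminus\cS$.
\end{Proposition}

We will argue by induction on $m=\max_{G\in\cK}m(G)$. The difficulty is the factor $\mathbb A^m$, along which a blowup brings no improvement. For example, $x_1^2+x_2^2+x_3^2+w^k$ with $k>4$ degenerates to the product of a quadric cone and a line. The remedy is to lower the weight of $w$ until the term $w^k$ becomes visible.

\subsection{Lowering the weights}
Let $\cC$ be the class of cones $C$ with $C[w_1,\dots,w_m]\in\cK$, where $\deg w_k=b$. It is open in families of cones. By Lemma~\ref{split} and the maximality of $m$, its members have no derivations of negative degree. Each has a presentation $C=\C[x]/(g_j)$ with $a_l=\deg x_l$ and $d_j=\deg g_j$ in $\Gamma$. We use only such presentations.

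Suppose $m>0$. Consider the numbers $(d-\lambda)/k$, where $d\in\Gamma$, $k\in\mathbb Z_{>0}$, and $\lambda<d$ is a possibly empty sum of elements of $\Gamma$. They accumulate only at $0$. List those smaller than $b_0=b$ as $b_1>b_2>\cdots$.

Put $\cK_0=\cK$. For $i\geq1$, let $\cK_i$ be the class of cones $G$ containing a regular sequence $w_1,\dots,w_m$ of degree $b_i$ with $G/(w)\in\cC$. For $i\ge0$, let $\cK_i^+\subset\cK_i$ consist of the cones $C[w]$ with $C\in\cC$ and $\deg w_k=b_i$. Write $\cS_i=\cS(\cK_i)$.

\begin{Lemma}\label{lower}
Each $(\cU,\cK_i)$ is a stratum. On $\cK_i$ we have $m(G)\le m$, with equality exactly on $\cK_i^+$. Moreover $\cS_{i+1}=\cS(\cK_i^+)$.
\end{Lemma}
\begin{proof}
Assume that $(\cU,\cK_i)$ is a stratum. The claim about $m(G)$ follows from Lemma~\ref{split}(1), since $\dim G_{b_i}=m$ when $i\ge1$. We prove the last claim, and that $(\cU,\cK_{i+1})$ is a stratum.

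\underline{Step 1}: \emph{Adapted coordinates.} By (W1) and (W2), $R\in\cS(\cK_i^+)$ exactly when $\fm$ has generators $(x,w)$ satisfying relations $g_j(x)+h_j(x,w)=0$, for some $C=\C[x]/(g_j)\in\cC$, where every monomial $x^\alpha w^\beta$ of $h_j$ obeys
\begin{equation}\label{ad1}
a\cdot\alpha+b_i|\beta|>d_j.
\end{equation}
We call such generators \emph{$i$-adapted}. By the choice of $b_{i+1}$, condition \eqref{ad1} is equivalent to
\begin{equation}\label{ad2}
a\cdot\alpha+b_{i+1}|\beta|\ge d_j,\quad\text{with strict inequality if }\beta=0.
\end{equation}

Let $F_e$ be the weighting with weights $a$ on $x$ and $e$ on $w$. For $b_{i+1}<e\le b_i$ its graded ring is $C[w]$, by (W2). Fix a graded section $\iota:C\to\C[x]$. By (W1), each $f\in R$ has a unique expansion $\sum\iota(c_{\lambda\beta})w^\beta$ with $c_{\lambda\beta}\in C_\lambda$, and
\begin{equation}\label{exp}
F_e^\mu=\{f:\ c_{\lambda\beta}=0\text{ whenever }\lambda+e|\beta|<\mu\}.
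\end{equation}
Apply this to each monomial in $(x,w)$ and let $e\downarrow b_{i+1}$. This shows that \eqref{exp} also holds for $e=b_{i+1}$.

\underline{Step 2}: \emph{$\cS_{i+1}=\cS(\cK_i^+)$.} Let $(x,w)$ be $i$-adapted and let $G$ be the graded ring of $F_{b_{i+1}}$. By \eqref{exp}, $G$ is free over $\C[w]$ and $G/(w)$ has the Hilbert function of $C$. By \eqref{ad2}, $G/(w)$ is a quotient of $C$, so it equals $C$. Hence $G$ is a normal domain. It is $\Q$-Gorenstein by Lemma~\ref{deg} and klt by inversion of adjunction. So $G\in\cK_{i+1}$.

Conversely, a cone in $\cK_{i+1}$ has a presentation with generators $(x,w)$ and relations congruent to the $g_j$ modulo $(w)$. If it is the graded ring of a weighting of $R$, then the lifted relations satisfy \eqref{ad2}. So every such weighting is $F_{b_{i+1}}$ for some $i$-adapted generators. This presentation also gives (S5), with the set $\Gamma\cup\{b_{i+1}\}$. Axiom (S1) now follows from (S1) and (S3) for $\cK_i$, together with Lemma~\ref{split}(3).

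\underline{Step 3}: \emph{Uniqueness.} Let $(x,w)$ and $(x',w')$ be $i$-adapted, for cones $C$ and $C'$. By (S2) for $\cK_i$ we have $F_{b_i}=F'_{b_i}$, and so $C\cong C'$ by \eqref{kernel}. By \eqref{exp}, $F_e$ and $F'_e$ then have the same colengths for every $e\in[b_{i+1},b_i]$. Also $w'_k\in\fm=F_e^e$. Hence $F'_e=F_e$ exactly when, for every $l$, each term in the expansion of $x'_l$ satisfies $\lambda+e|\beta|\ge a'_l$.

This holds on an interval $[e_0,b_i]$. Suppose $e_0>b_{i+1}$. Then some $x'_l$ has a term with $\beta\neq0$ and $\lambda+e_0|\beta|=a'_l$. So the class of $x'_l$ in $\gr_{F_{e_0}}R=C[w]=C'[w']$ lies in $C'$ but not in $C$. This contradicts \eqref{kernel}, and (S2) follows.

\underline{Step 4}: \emph{Families.} Take a family of germs in $\cS_{i+1}$. By Lemma~\ref{split}(3), its graded algebra for $\cK_i$ is locally $\mathbf C[w]$ with $\mathbf C$ flat over the base. Lift generators, and choose a graded section $\iota$ that is linear over the base. Every formal function along the section of the family then has a unique expansion as in Step 1, with $c_{\lambda\beta}\in\mathbf C_\lambda$.

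Define $\mathbf F^\mu$ by \eqref{exp} with $e=b_{i+1}$. Since the base is reduced, $\mathbf F^\mu$ consists exactly of the functions that lie in $F^\mu_{b_{i+1}}$ on every fiber. So it is an ideal, it does not depend on the choices, and its quotient is locally free of finite rank. This is (S3).

Finally, suppose one fiber of a family of cones lies in $\cK_{i+1}$, and lift its $w_k$. Near that fiber they form a regular sequence, and the quotient is flat with normal fibers. By adjunction and its inversion, the quotient is a family of cones near that fiber. Since $\cC$ is open, (S4) follows.
\end{proof}

\subsection{The center}
Put $\cS_\infty=\bigcap_i\cS_i$ if $m>0$, and $\cS_\infty=\cS$ if $m=0$.

\begin{Lemma}\label{center}
Suppose all germs of a model $\fY$ lie in $\cU$ and some lie in $\cS_\infty$. There is an admissible morphism $\fY'\to\fY$ such that all germs of $\fY'$ lie in $\cU\setminus\cS_\infty$.
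\end{Lemma}
\begin{proof}
Let $y$ be a point of a chart $U$ whose germ $R$ lies in $\cS_\infty$. Write its cone in $\cK$ as $C[w]$, with $C=\C[x]/(g_j)$.

\underline{Step 1}: \emph{Coordinates.} We claim that on an \'etale neighborhood of $y$ there are functions $(x,w)$ generating $\fm$, and functions $p_{j\alpha}$, such that
\begin{equation}\label{ad3}
g_j(x)=\sum_\alpha p_{j\alpha}x^\alpha,\qquad p_{j\alpha}(y)=0\ \text{ if }a\cdot\alpha=d_j.
\end{equation}
Here $\alpha$ runs over the finitely many minimal exponents with $a\cdot\alpha\ge d_j$.

The equations form a finite polynomial system in $x,w,p$, and the side conditions depend only on classes modulo $\fm^2$. By strong Artin approximation \cite[Theorem 6.1]{Art}, there is $k$ such that any solution modulo $\fm^k$ agrees modulo $\fm^2$ with an exact solution in the henselization.

If $m=0$, then (W1) gives a solution in $R$. If $m>0$, there are $i$-adapted generators for every $i$. They are also $0$-adapted, so by \eqref{kernel} their cone is isomorphic to $C$, and we may use the fixed presentation. In \eqref{ad1}, the monomials with $a\cdot\alpha<d_j$ have $|\beta|\geq k$ once $i$ is large. So we get a solution modulo $\fm^k$, which proves the claim.

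\underline{Step 2}: \emph{The filtration.} Let $\cI^\mu\subset\cO_U$ be generated by the monomials in $x$ of weight at least $\mu$, and put $W=V(x)$. If $m>0$, the generators in \eqref{ad3} are $i$-adapted for every $i$. So \eqref{exp} holds for $0<e\le b$, and in the limit for $e=0$. Thus
\[\cI^\mu R=\bigcap_iF^\mu_{b_i},\]
which by (S2) depends only on $R$. If $m=0$, then $\cI^\bullet R$ is the weighting of (S2).

In both cases the expansion shows that $\widehat\cO_{W,y}=\C[[w]]$, and that $N=\Spec\gr_\cI\cO_U$ is flat over $W$ at $y$, with fiber $\Spec C$. Shrink $U$ so that $K_U$ is torsion, $W$ is smooth and connected with \'etale coordinates $w$, and $N\to W$ is flat with normal fibers. We may also assume that $N$ is cut out in $W\times\Spec\C[x]$ by the initial forms of the relations \eqref{ad3}.

Fix a rounding $\ell$ of $\Gamma$, and let $\cJ^\bullet$ be the filtration given by the weights $\ell(a_l)$ on $x$. The initial forms do not change, so $\gr_\cJ\cO_U=\gr_\cI\cO_U$, as in (W2). By Lemma~\ref{deg}, $N$ is $\Q$-Gorenstein. After shrinking again, $N\to W$ is a family of cones and all its fibers $\Spec C_{y'}$ lie in $\cC$.

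At each $y'\in W$, the functions $(x,w-w(y'))$ satisfy relations of the form \eqref{ad3} for $C_{y'}$. Hence $y'\in\cS_\infty$, and $\cI^\bullet$ is the intrinsic filtration at $y'$ too.

\underline{Step 3}: \emph{The local blowup.} Let $\mathcal D^\circ\subset\mathcal D$ be the complement of the zero locus of $\bigoplus_{k>0}\cJ^ku^{-k}$. The weighted blowup $U'=[\mathcal D^\circ/\C^*]$ is proper over $U$ and is an isomorphism over $U\setminus W$. Its exceptional divisor $\mathcal E=[(N\setminus W)/\C^*]$ is Cartier, and $-\mathcal E$ is relatively ample. The stack $U'$ is normal and $\Q$-Gorenstein by Lemma~\ref{deg}. Since $N$ is klt, $(U',\mathcal E)$ is plt by inversion of adjunction.

Let $q\in\mathcal E$ lie over $y'\in W$, and lift it to $z\in N\setminus W$. We use two deformations to the normal cone, both covered by Lemma~\ref{deg}.
\begin{itemize}
\item The germ $(U',q)$ degenerates to $(\mathcal E\times\mathbb A^1,(q,0))$. This is the germ $(N,z)$, because $N\setminus W\to\mathcal E$ is a $\C^*$-torsor.
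\item The germ $(N,z)$ degenerates to $(\Spec C_{y'}\times\mathbb A^m,(z,0))$.
\end{itemize}
Since $z$ is not the vertex, the last germ lies in $\cU\setminus\cS$ by Lemma~\ref{split}(2). So $(U',q)$ lies in $\cU\setminus\cS$. By openness and properness, we can shrink $U$ so that no point of $U\setminus W$ lies in $\cS$. In particular, $W$ is exactly the $\cS_\infty$-locus of $U$.

\underline{Step 4}: \emph{Gluing.} We have shown that the $\cS_\infty$-locus of $\fY$ is a smooth closed substack. It has codimension at least two, since its points are singular. The filtration $\cI^\bullet$ is intrinsic, so it descends to $\fY$. So does $\cJ^\bullet$, because the defining property of a rounding gives
\[\cJ^k=\sum\cI^{\gamma_1}\cdots\cI^{\gamma_r},\]
where the sum is over $\gamma_1,\dots,\gamma_r\in\Gamma$ with $\sum\ell(\gamma_t)\ge k$.

Let $\pi:\fY'\to\fY$ be the resulting weighted blowup. Its germs lie in $\cU\setminus\cS_\infty$. Its stabilizers embed in products of $\C^*$ with stabilizers of $\fY$, so they are abelian.

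The components $\mathcal E_t$ of $\mathcal E$ lie over disjoint centers, and $K_{\fY'}+\mathcal E=\pi^*K_\fY+\sum A_t\mathcal E_t$ with $A_t>0$. For small $\epsilon>0$, the pair $(\fY',(1-\epsilon)\mathcal E)$ is klt and $-(K_{\fY'}+(1-\epsilon)\mathcal E)$ is relatively ample. Both properties descend to the coarse space once the branch divisor is added to the boundary. The image of $\mathcal E$ serves as $\Xi$. So $\pi$ is admissible.
\end{proof}

\subsection{Termination}
\begin{proof}[Proof of Proposition~\ref{remove}]
By Lemma~\ref{center} we may assume that no germ of $\fY$ lies in $\cS_\infty$. If $m=0$ we are done. Otherwise the $\cS_i$-loci of $\fY$ are closed, decreasing, and have empty intersection. So the $\cS_r$-locus is empty for some $r$.

By Lemmas~\ref{split}(3) and~\ref{lower}, each pair $(\cU\setminus\cS_{i+1},\,\cK_i\setminus\cK_i^+)$ is a stratum. Its class of germs is $\cS_i\setminus\cS_{i+1}$, and its cones have $m(G)<m$. Apply the induction hypothesis to these strata for $i=r-1,\dots,0$ in turn.
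\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
We may assume $n\geq2$. Regard the variety as a model. While the model is singular, Lemma~\ref{first} (applied to an atlas) and Proposition~\ref{remove} strictly increase its least local volume. By (V1), we reach a smooth model after finitely many steps.

Bergh's theorem \cite{Ber} says that a smooth stack with finite abelian stabilizers acquires a smooth coarse space after finitely many blowups along smooth closed substacks and root constructions along smooth divisors. Root constructions and blowups of divisors do not change the coarse space. The other blowups are admissible, by the last paragraph of the proof of Lemma~\ref{center}.
\end{proof}

\section{Estimates on a Numerical Threshold}

Let $Y$ be a normal projective variety, $L$ an ample $\Q$-divisor, and $V=L^n$. A \emph{test divisor} is an effective $\mathbb R$-divisor $D$ on a projective resolution $Z\to Y$ such that $L-D$ is big.

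Let $\gamma=\langle(L-D)^{n-1}\rangle$ be the positive intersection product. We recall its properties from \cite{BFJ}. The volume is $C^1$ on the big cone, and its derivative at $L-D$ in the direction $\xi$ is $n\,\xi\cdot\gamma$. In particular $(L-D)\cdot\gamma=\vol(L-D)$. There are Fujita approximations, that is, nef classes $P$ on higher models with $L-D-P$ pseudoeffective, such that $P^n\to\vol(L-D)$ and the pushforwards of $P^{n-1}$ tend to $\gamma$. For a prime divisor $E$, the number $E\cdot\gamma$ is the restricted volume of $L-D$ on $E$.

Put
\[\Theta=L^{n-1}-\gamma,\qquad v(D)=V-\vol(L-D),\qquad\Phi(D)=D_{\rm red}\cdot\gamma-K_Z\cdot\Theta.\]

\begin{Definition}
$\tau(L)$ is the supremum of the numbers $c\le\overline S(L)$ such that $n\Phi(D)\ge c\,v(D)$ for all test divisors $D$.
\end{Definition}

The properties above show that $\gamma$ is nonnegative on pseudoeffective classes and that $\Theta$ is nonnegative on nef classes. If $E\not\subset\operatorname{Supp}D$, then $D|_E$ is effective, and so
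\begin{equation}\label{restr}
0\le E\cdot\gamma\le E\cdot L^{n-1}.
\end{equation}
Write $\eta=v(D)/V$. We have $D\cdot\gamma=L\cdot\gamma-(1-\eta)V$, and the Khovanskii--Teissier inequality gives $L\cdot\gamma\ge(1-\eta)^{(n-1)/n}V$. Therefore
\begin{equation}\label{KT}
L\cdot\Theta\le v(D),\qquad D\cdot\gamma\ge\frac{1-\eta}{n}\,v(D).
\end{equation}
For a klt pair $(Y,\Delta)$, define
\[\Ent(D)=\sum_{E\subset\operatorname{Supp}D}A_{Y,\Delta}(E)\,E\cdot\gamma.\]

\begin{Lemma}\label{basic}
$\Phi(D)\ge\Ent(D)-(K_Y+\Delta)\cdot\Theta$, with equality if $\Delta=0$.
\end{Lemma}
\begin{proof}
Write $A=A_{Y,\Delta}$, so that $K_Z=K_Y+\Delta+\sum(A(E)-1)E$. The difference of the two sides is
\[\sum_{E\subset\operatorname{Supp}D}(1-A(E))\,E\cdot L^{n-1}+\sum_{E\not\subset\operatorname{Supp}D}(1-A(E))\,E\cdot\Theta.\]
If $E$ is exceptional over $Y$, then $E\cdot L^{n-1}=0$ and its term vanishes by \eqref{restr}. Otherwise $1-A(E)$ is a coefficient of $\Delta$, and the term is nonnegative by \eqref{restr}.
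\end{proof}

The next lemma is a convexity argument familiar from the valuative theory of K-stability.

\begin{Lemma}\label{iso}
Let $(Y,\Delta)$ be klt and $H$ ample. There is $\kappa>0$ with the following property. If $L'$ and $kH-L'$ are ample, $L'-D$ is big, and $\vol(L'-D)\ge(1-\eta)L'^n$, then
\[\kappa\,\ord_ED\le k\,\eta^{1/n}A_{Y,\Delta}(E)\qquad\text{for all prime divisors }E\subset Z.\]
\end{Lemma}
\begin{proof}
The alpha invariant of $H$ is positive \cite{BHJ}. That is, there is $\kappa>0$ with $\kappa\ord_E(H')\le A_{Y,\Delta}(E)$ for all $E$ and all effective $H'\sim_\Q H$.

Consider the Okounkov body \cite{LM} of $L'$ for a flag starting with $E$. Its first coordinate ranges over an interval $[0,T]$ with $\kappa T\le kA_{Y,\Delta}(E)$. Let $t=\ord_ED$. The part of the body where the first coordinate is at most $t$ contains a copy of the body scaled by $t/T$. Hence
\[\vol(L'-D)\le\vol(L'-tE)\le(1-(t/T)^n)L'^n,\]
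and so $t\le\eta^{1/n}T$.
\end{proof}

We can now prove the blowup theorem for $\tau$. It is a numerical counterpart of the openness result in \cite{BJT}, and it allows both varieties to be singular.

\begin{Proposition}\label{blow}
Let $\pi:Y'\to Y$ be a Fano blowup and $L_\epsilon=\pi^*L-\epsilon\Xi$, with $\epsilon>0$ small and rational. Then $\liminf_{\epsilon\to0}\tau(L_\epsilon)\ge\tau(L)$.
\end{Proposition}
\begin{proof}
Fix $c<c'<\tau(L)$. Since $\overline S(L_\epsilon)\to\overline S(L)$, we have $c<\overline S(L_\epsilon)$ for small $\epsilon$. Let $D$ be a test divisor for $L_\epsilon$ and put $\eta=v(D)/L_\epsilon^n$. All constants below are independent of $\epsilon$ and $D$.

Choose $C>0$ so that $C\pi^*L-(K_{Y'}+\Delta)$ is ample. Then so is $CL_\epsilon-(K_{Y'}+\Delta)$ for small $\epsilon$. By Lemma~\ref{basic} and \eqref{KT},
\[\Phi(D)\ge\Ent(D)-Cv(D).\]
If $0<\eta\le1/2$, then Lemma~\ref{iso} and \eqref{KT} give
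\[\Ent(D)\ge\kappa\,\eta^{-1/n}D\cdot\gamma\ge\frac{\kappa}{2n}\,\eta^{-1/n}v(D).\]
So there is $\eta_0>0$ such that $n\Phi(D)\ge c\,v(D)$ whenever $0\le\eta\le\eta_0$.

Now suppose $\eta\ge\eta_0$. The divisor $\widetilde D=D+\epsilon\Xi$ is a test divisor for $L$ with the same class $\gamma$. By \eqref{restr},
\[\Phi(\widetilde D)-\Phi(D)\le\Xi_{\rm red}\cdot L_\epsilon^{n-1}+K_{Y'}\cdot(L_\epsilon^{n-1}-(\pi^*L)^{n-1}),\]
where the right side is computed on $Y'$. It is $O(\epsilon)$ because $\Xi$ is exceptional. Also $v(\widetilde D)-v(D)=L^n-L_\epsilon^n=O(\epsilon)$. Hence $n\Phi(D)\ge c'v(D)-O(\epsilon)$. Since $v(D)\geq\eta_0L_\epsilon^n$, this is at least $c\,v(D)$ for small $\epsilon$.
\end{proof}

\begin{Proposition}\label{mori}
Let $f:Y\to B$ be a morphism of projective varieties with $Y$ klt, $\dim B<n$, and $-K_Y$ $f$-ample. Then $\tau(L)>0$ for some ample $L$ on $Y$.
\end{Proposition}
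\begin{proof}
Let $H$ be the pullback of an ample divisor on $B$ such that $Q=H-K_Y$ is ample. Fix a large integer $t$, to be chosen, and then an integer $k\ge\max(4n,2(1+t)^n)$. Put $L=Q+kH$. Since $H^n=0$, binomial expansion gives
\begin{equation}\label{QV}
n\,Q\cdot L^{n-1}\ge V.
\end{equation}
Also $H\cdot L^{n-1}\le V/k$. So $\overline S(L)\ge1-n/k\geq n/k$.

Let $D$ be a test divisor and write $v=v(D)$. By \eqref{KT}, $H\cdot\Theta\le L\cdot\Theta/k\le v/k$. So Lemma~\ref{basic} gives
\[\Phi(D)\ge\Ent(D)+Q\cdot\Theta-v/k.\]
We show that $\Ent(D)+Q\cdot\Theta\ge2v/k$, which implies $\tau(L)\ge n/k$. We may assume that $Q\cdot\Theta\le2v/k$.

First we claim that
\begin{equation}\label{Dg}
D\cdot\gamma\ge v/(4n^2).
\end{equation}
If $\vol(L-D)\ge V/(4n)$, this follows from \eqref{KT}. Otherwise \eqref{QV} gives
\[D\cdot\gamma\ge Q\cdot\gamma-\vol(L-D)\ge\frac Vn-\frac{2V}k-\frac V{4n}\ge\frac V{4n}.\]

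Next we apply Lemma~\ref{iso} to $L'=L+tQ$. Let $P$ be a Fujita approximation of $L-D$. The class $L-P$ is pseudoeffective and $L-Q$ is nef. So for $1\le j\le n-1$,
\[Q^j\cdot(L^{n-j}-P^{n-j})=(L-P)\cdot Q^j\cdot\sum_{r=0}^{n-j-1}L^{n-j-1-r}P^r\le Q\cdot(L^{n-1}-P^{n-1}).\]
Expand $(L+tQ)^n-(P+tQ)^n$ and pass to the limit in $P$. This gives
\[L'^n-\vol(L'-D)\le v+(1+t)^nQ\cdot\Theta\le2V.\]
On the other hand, $L'^n\ge tV$ by \eqref{QV}. So we may take $\eta=2/t$.

There is a constant $C$, independent of $t$ and $k$, such that $CkQ-L'$ is ample. Lemma~\ref{iso}, with the fixed ample class $Q$, and \eqref{Dg} now give
\[\Ent(D)\ge\frac{\kappa\,(t/2)^{1/n}}{Ck}\,D\cdot\gamma\ge\frac{\kappa\,(t/2)^{1/n}}{4n^2C}\cdot\frac vk.\]
For $t$ large this is at least $2v/k$.
\end{proof}

\section{From the Threshold to Scalar Curvature}

\begin{Proposition}\label{metric}
Let $X$ be a projective manifold, $L$ an ample $\Q$-divisor and $c<\tau(L)$. Then $2\pi c_1(L)$ contains a K\"ahler metric with $S>c$.
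\end{Proposition}

For $c=0$, everything after Lemma~\ref{slope} below is contained in \cite{Sha1,Sha2}. We need other values of $c$, so we give the argument in full.

Fix a K\"ahler form $\omega\in2\pi c_1(L)$ and write $\omega_\phi=\omega+\sqrt{-1}\partial\overline\partial\phi$. Let $\mathbf M$ be the Mabuchi functional and $\mathbf E$ the Monge--Amp\`ere energy, both normalized by the volume. Let $\mathbf J(\phi)$ be the $\omega^n$-average of $\phi$ minus $\mathbf E(\phi)$. A superscript ``na'' denotes the non-Archimedean counterpart of a functional.

\subsection{Coercivity}
We use the following facts from \cite{BJ1,BJ2}. A non-Archimedean measure $\mu$ has energy
\[\|\mu\|_L=\sup_\psi\Big(\mathbf E^{\rm na}_L(\psi)-\int\psi\,d\mu\Big),\]
where $\psi$ runs over the $L$-psh functions. When finite, the energy is differentiable in $L$. If $\varphi$ has finite energy and Monge--Amp\`ere measure $\mu$, then $\varphi$ attains the supremum and
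\[\mathbf M^{\rm na}(\varphi)=\int A_X\,d\mu+\nabla_{K_X}\|\mu\|_L.\]
Finally, $\mu$ is a limit of measures supported on finitely many divisorial valuations, in such a way that $\mathbf M^{\rm na}$ and $\mathbf J^{\rm na}$ of their potentials converge.

The computation below extends that of \cite{DL} for a single valuation; compare \cite{MW}.

\begin{Lemma}\label{slope}
$\mathbf M^{\rm na}\ge(\tau(L)-\overline S(L))\,\mathbf J^{\rm na}$ on potentials of finite energy.
\end{Lemma}
\begin{proof}
We may assume that $\sup\varphi=0$ and $\mu=m_0\delta_{\rm triv}+\sum m_i\delta_{v_i}$. Here the $v_i=r_i\ord_{E_i}$ are distinct, and the $E_i$ lie on one resolution $Z$. For real numbers $t_i$ and $\lambda\geq0$, let $D_\lambda$ be the least effective divisor with $v_i(D_\lambda)\ge t_i-\lambda$ for all $i$.

The largest $L$-psh function $\psi\le0$ with $\psi(v_i)\le-t_i$ comes from the filtration of the section ring by the divisors $D_\lambda$. Its energy is the volume of that filtration \cite{BJ1}, namely
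\[e_L(t)=-\int_0^\infty\Big(1-\frac{\vol(L-D_\lambda)}{L^n}\Big)d\lambda.\]
Therefore $\|\mu\|_{L'}\ge e_{L'}(t)+\sum m_it_i$ for all ample $L'$ and all $t$.

Now take $L'=L$ and $t_i=-\varphi(v_i)$. Then $\varphi\le\psi$, so $\mathbf E^{\rm na}(\varphi)\le e_L(t)$. Since $\varphi$ attains the supremum, equality holds in both inequalities. In particular
\[\mathbf J^{\rm na}(\varphi)=-e_L(t)=\frac1V\int_0^\infty\big(V-\vol(L-D_\lambda)\big)\,d\lambda.\]
Moreover, the two sides of the inequality for $\|\mu\|_{L'}$ have the same derivatives at this point.

We may differentiate under the integral. Indeed, $\vol$ is locally Lipschitz, and $L-D_\lambda$ lies on the boundary of the big cone for at most one $\lambda$. Let $I$ be the set of $\lambda$ for which it is big. The $t_i$-derivative says that $m_ir_i$ is the integral of $\frac nV E_i\cdot\gamma_\lambda$ over those $\lambda\in I$ for which $v_i(D_\lambda)=t_i-\lambda>0$. Summing over $i$, and then differentiating in $L'$, we get
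\[\int A_X\,d\mu=\frac nV\int_I\Ent(D_\lambda)\,d\lambda,\qquad
\nabla_{K_X}\|\mu\|_L=-\frac1V\int_I\big(nK_X\cdot\Theta_\lambda+\overline S\,v(D_\lambda)\big)d\lambda.\]
By the equality case of Lemma~\ref{basic},
\[\mathbf M^{\rm na}(\varphi)=\frac1V\int_I\big(n\Phi(D_\lambda)-\overline S\,v(D_\lambda)\big)d\lambda\ge\frac{\tau-\overline S}V\int_Iv(D_\lambda)\,d\lambda.\]
Since $\tau\le\overline S$, the lemma follows.
\end{proof}

Put $s_*=\overline S(L)-c>0$. We claim that for some $\delta,C>0$,
\begin{equation}\label{coer}
\mathbf M+s_*\mathbf J\ge\delta\mathbf J-C.
\end{equation}
The left side is convex along geodesics \cite{BB}. Suppose \eqref{coer} fails. Then the compactness argument of \cite{BBJ} gives a finite energy geodesic ray $u_t$ with $\sup u_t=0$ and $\mathbf E(u_t)=-t$, along which $\mathbf M+s_*\mathbf J$ has slope at most $0$.

By C. Li \cite{Li2}, a ray with finite Mabuchi slope is maximal, and its Mabuchi slope is at least $\mathbf M^{\rm na}(\varphi)$, where $\varphi$ is its non-Archimedean limit. By maximality, $\mathbf J^{\rm na}(\varphi)$ is the slope of $\mathbf J$, which is $1$. Lemma~\ref{slope} then shows that the slope of $\mathbf M+s_*\mathbf J$ is at least $\tau(L)-c>0$. This contradiction proves \eqref{coer}.

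\subsection{The equation}
\begin{proof}[Proof of Proposition~\ref{metric}]
Choose $s_0>s_*$ so that $\Omega=s_0^{-1}(S(\omega)-\overline S+s_0)\,\omega^n$ is positive. For $s\in[s_*,s_0]$ consider Sha's equation
\begin{equation}\label{eqn}
S(\omega_\phi)=\overline S-s+s\,\frac\Omega{\omega_\phi^n},\qquad\sup\phi=0.
\end{equation}
For $s=s_0$ it is solved by $\phi=0$. A solution for $s=s_*$ has $S(\omega_\phi)>c$. We show that the set of $s$ for which it is solvable is open and closed.

Equation \eqref{eqn} is the Euler--Lagrange equation of $\mathbf M+s\mathbf J_\Omega$, where $\mathbf J_\Omega$ is defined like $\mathbf J$ with the $\Omega$-average. At a solution, the Hessian in the direction $\xi$ is a positive multiple of
\[\int|\overline\partial\nabla^{1,0}\xi|^2_\phi\,\omega_\phi^n+s\int|\partial\xi|_\phi^2\,\Omega.\]
So the linearization is elliptic, self-adjoint and invertible modulo constants. This gives openness.

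By convexity \cite{BB}, a solution minimizes $\mathbf M+s\mathbf J_\Omega$. Since $\mathbf J_\Omega-\mathbf J$ is bounded, \eqref{coer} bounds $\mathbf J(\phi)$ and $\mathbf M(\phi)$. Hence it bounds the entropy $\int he^h\omega^n$, where $\omega_\phi^n=e^h\omega^n$. We have
\[\Delta_\phi h=-S(\omega_\phi)+\tr_\phi\Ric(\omega),\qquad S(\omega_\phi)\le C\ \text{ where }h\ge0.\]
We first bound $\phi$, following \cite{CC,DD}.

Fix $\Lambda\ge2$ with $-(\Lambda-1)\omega\le\Ric(\omega)\le\Lambda\omega$. Fix $\kappa\in(0,1)$ such that $\int e^{-2\kappa\psi}\omega^n$ is uniformly bounded over $\omega$-psh functions with $\sup\psi=0$. Put $\theta=\kappa/\Lambda<1/2$. By Yau's theorem, solve
\[\omega_\psi^n=a\sqrt{1+h^2}\;\omega_\phi^n,\qquad\sup\psi=0.\]
The entropy bound gives $a\ge C^{-1}$. Hence $\omega_\phi^n\le\theta^n\omega_\psi^n+C_1\omega^n$ for a uniform constant $C_1$.

The set $\{\phi\le-t\}$ has volume at most $C/t$. So for a uniform $t$ there is a smooth function $g>0$, of average $1$ and uniformly bounded in $L^2$, with $g>2^nC_1$ on this set. Solve $\omega_\chi^n=g\,\omega^n$ with $\sup\chi=0$. By Ko\l odziej's estimate \cite{Kol}, $\chi$ is uniformly bounded.

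At a minimum of $\phi-\theta\psi-(1-\theta)\chi$ we have $\omega_\phi^n\ge\theta^n\omega_\psi^n+2^{-n}g\,\omega^n$. So $\phi>-t$ at that point, and the minimum is at least $-t$. Therefore $\kappa\psi-\Lambda\phi\le C$ everywhere.

At a maximum of $h+\kappa\psi-\Lambda\phi$, the arithmetic-geometric mean inequality gives
\[0\ge-S(\omega_\phi)-n\Lambda+n\kappa\big(a\sqrt{1+h^2}\big)^{1/n}.\]
So $h\le C$ at that point, and hence $h\le C-\kappa\psi$ everywhere. Thus $e^h$ is bounded in $L^2$, and $\phi$ is bounded by \cite{Kol}.

At a minimum of $h+\Lambda\phi$ we have $S(\omega_\phi)\le n\Lambda$. By \eqref{eqn}, $h\ge-C$ at that point, and hence everywhere. So $S(\omega_\phi)$ is uniformly bounded. By Chen--Cheng \cite{CC}, bounds on the scalar curvature and the entropy give bounds on $\phi$ in $W^{4,p}$ and on $h$ in $W^{2,p}$ for all $p<\infty$. Elliptic regularity applied to \eqref{eqn} then bounds all derivatives. This gives closedness.
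\end{proof}

\section{Proof of the Main Theorem}

We first combine the previous sections into a blowup theorem for singular varieties.

\begin{Theorem}\label{sing}
Let $Y$ be a projective klt variety and $M$ a projective manifold birational to $Y$. There is a blowup $M'$ of $M$ with a birational morphism $\pi:M'\to Y$ that has the following property. For every ample $L$ on $Y$ and every $c<\tau(L)$, there are K\"ahler metrics $\omega_i$ on $M'$ with $S(\omega_i)>c$ and $[\omega_i/2\pi]\to\pi^*c_1(L)$.
\end{Theorem}
\begin{proof}
Take the resolution $X\to Y$ of Theorem~\ref{C}. By Hironaka's theorem, the map $X\dashrightarrow M$ becomes a morphism $M'\to M$ after finitely many blowups along submanifolds. Then $\pi:M'\to Y$ is a composition of Fano blowups. Applying Proposition~\ref{blow} to each in turn gives ample $\Q$-divisors $L_i\to\pi^*L$ with $\tau(L_i)>c$. Now apply Proposition~\ref{metric}.
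\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
(1) If $M$ is uniruled, then $K_M$ is not pseudoeffective. By \cite[Corollary 1.3.3]{BCHM}, $M$ is birational to a Mori fiber space $Y\to B$ with $Y$ klt. Proposition~\ref{mori} gives an ample $L$ on $Y$ with $\tau(L)>0$. Apply Theorem~\ref{sing} with $c=0$.

(2) If $M$ is uniruled, then $\vol(K_M)=0$, and we scale down the metric from (1). Otherwise $K_M$ is pseudoeffective \cite{BDPP}.

Suppose $S(\omega)\ge-n$ on a blowup $M'$, and put $\alpha=[\omega/2\pi]$. Integration gives $K_{M'}\cdot\alpha^{n-1}\le\alpha^n$. Fujita approximation and the Khovanskii--Teissier inequality give
\[K_{M'}\cdot\alpha^{n-1}\ge\vol(K_M)^{1/n}(\alpha^n)^{(n-1)/n}.\]
Hence $\Vol(\omega)\ge\vol(K_M)$.

For the reverse inequality, let $\Delta_M$ be a small ample $\Q$-divisor with $(M,\Delta_M)$ klt. By \cite{BCHM} this pair has a $\Q$-factorial klt minimal model $(Y,\Delta)$. So $K_Y+\Delta$ is nef, and $(K_Y+\Delta)^n=\vol(K_M+\Delta_M)$. Let $L$ be the sum of $K_Y+\Delta$ and a small ample $\Q$-divisor. Then $L^n$ can be made arbitrarily close to $\vol(K_M)$.

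Since $L-K_Y$ is pseudoeffective, $\overline S(L)\ge-n$. Since $L-(K_Y+\Delta)$ is nef, Lemma~\ref{basic} and \eqref{KT} give
\[\Phi(D)\ge-L\cdot\Theta\ge-v(D).\]
Hence $\tau(L)\ge-n$. For any $c<-n$, Theorem~\ref{sing} gives metrics on a blowup of $M$ with $S>c$ and volume arbitrarily close to $L^n$. Multiply them by $|c|/n$ and let $c\to-n$.
\end{proof}

\section{Uniruled Manifolds and Further Discussion}

\subsection{The classification}
\begin{proof}[Proof of Theorem~\ref{B}]
Clearly (3) implies (2), and (2) implies (1). Under (1), some blowup $M'$ has a K\"ahler class $\alpha$ with $K_{M'}\cdot\alpha^{n-1}<0$. So $K_{M'}$ is not pseudoeffective, and neither is $K_M$; compare \cite{HW}. Conditions (4) and (5) are equivalent by \cite{BDPP}. Since uniruledness is a birational property, Theorem~\ref{A} shows that (5) implies (3).
\end{proof}

In particular, each of the examples in \cite{SW2} has a blowup with a K\"ahler metric of positive scalar curvature. So for $n\ge3$, the existence of such a metric is not a birational invariant.

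\subsection{Further questions}
Our results concern lower bounds on scalar curvature. They do not give a two-sided approximation like that of \cite{Bro}. We also do not address the conjecture that Kodaira dimension $-\infty$ implies uniruledness. Projectivity enters through the minimal model program, the theory of normalized volumes, and the estimates of section 4. We have not been able to remove it.

\begin{Question}
Does every uniruled compact K\"ahler manifold have a smooth modification with a K\"ahler metric of positive scalar curvature?
\end{Question}

Z. Sj\"ostr\"om Dyrefelt \cite{SD} proved that every projective manifold has a blowup with a K\"ahler metric of constant scalar curvature. Theorem~\ref{A} suggests that the sign can be controlled as well, but we do not prove this.

\begin{Question}
Does every uniruled projective manifold have a blowup with a K\"ahler metric of constant positive scalar curvature?
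\end{Question}

\end{document}
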